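# The Krylov–Safonov Harnack inequality without uniform ellipticity: sharp integrability and the exact class of weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A(x,t)$ be measurable and positive definite, and put $\Theta=(1+\operatorname{tr}A)^{n+1}/\det A$. We prove the Harnack inequality for $u_t=A:D^2u$ assuming only that $\Theta\in L^s$ for some $s>n+2$. For $n\ge3$ it fails for every $s<n+2$. For elliptic equations, the critical exponent of $(\operatorname{tr}A)^n/\det A$ is $n$. The examples disprove a conjecture of Bowman. For $A=\omega(x)a(x,t)$ with $a$ uniformly elliptic and $n\ge2$, we show that the scale-invariant Harnack inequality of Cho, Fang and Phan holds for all $a$ if and only if $\omega^{-n}\in A_\infty$. In particular, their smallness assumption can be removed.

## 1. Introduction

We study
$$u_t=A(x,t):D^2u \tag{1}$$
and
$$A(x):D^2u=0, \tag{2}$$
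where $A$ is a measurable symmetric $n\times n$ matrix, positive definite almost everywhere. For uniformly elliptic $A$, the Harnack inequality is due to Krylov and Safonov [KS].

In divergence form, uniform ellipticity can be relaxed in two ways. One may assume only integrability, as in Trudinger [Tr]; the essentially optimal exponents are due to Bella and Schäffner [BS]. Or one may assume a Muckenhoupt condition and obtain scale-invariant estimates [FKS, CS]. We prove sharp results of both kinds in non-divergence form.

### Previous results

Cho, Fang and Phan [CFP] treat (1) with $A=\omega(x)a(x,t)$ and $a$ uniformly elliptic. They prove a Harnack inequality when $\omega\in A_{1+1/n}$ has sufficiently small weighted mean oscillation. They ask whether the smallness can be removed.

For (2), suppose that $\lambda(x)I\le A\le I$ and $1/\lambda\in L^p$.

- Armstrong and Smart [AS] proved an oscillation estimate for $p\ge n$.
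- Bowman [B] proved an oscillation estimate and a logarithmic weak Harnack inequality for $p>n-1$. He proved the Harnack inequality for $p>\frac{n-1}{2}\big(n+2+\sqrt{n(n+4)}\big)$. He showed that the Harnack and weak Harnack inequalities fail for $p<n-1$, $n\ge3$, and conjectured that the Harnack inequality holds for all $p>n-1$.
- Kim and Lee [KL] proved a logarithmic Hessian estimate of order $p/(n-1)$ for bounded supersolutions when $p>n-1$.

I know of no earlier Harnack inequality for (1) under integrability assumptions alone.

### New results

Call a continuous function $u$ *admissible* if $u_t\in L^p_{\rm loc}$ and $D^2u\in L^q_{\rm loc}$ for some $n\le q<\infty$ with $\frac1p+\frac nq=1$. This includes $C^{2,1}$ (the class used in [CFP]), $W^{2,1}_{n+1,\rm loc}$, and time-independent functions in $W^{2,n}_{\rm loc}$. By Sobolev embedding and Fubini's theorem, such a function is differentiable in $x$ almost everywhere, and locally absolutely continuous in $t$ for almost every $x$.

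Solutions, subsolutions and supersolutions are admissible and satisfy the equation or inequality almost everywhere. Supersolutions satisfy $u_t\ge A:D^2u$. Put
$$\Theta=\frac{(1+\operatorname{tr}A)^{n+1}}{\det A}\ge1,\qquad \mathcal K=\frac{(\operatorname{tr}A)^n}{\det A}\ge 1,$$
$$Q=B_2\times(-4,0),\qquad Q^*=B_{3/2}\times(-\tfrac72,-\tfrac32),$$
$$Q^-=B_1\times(-3,-2),\qquad Q^+=B_1\times(-1,0).$$

**Theorem A (Harnack inequality).** *If $\Theta\in L^s(Q)$ with $n+2<s<\infty$, every nonnegative solution of (1) in $Q$ satisfies*
$$\sup_{Q^-}u\le \exp\Big(C\|\Theta\|_{L^s(Q)}^{\,s/(s-n-2)}\Big)\inf_{Q^+}u .$$
*If $\mathcal K\in L^s(B_2)$ with $n<s<\infty$, every nonnegative solution of (2) in $B_2$ satisfies*
$$\sup_{B_1}u\le \exp\Big(C\|\mathcal K\|_{L^s(B_2)}^{\,s/(s-n)}\Big)\inf_{B_1}u .$$
*Here $C=C(n,s)$.*

From now on, $N=n+2$ in the parabolic case and $N=n$ in the elliptic case.

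**Theorem B (sharpness).** *Let $n\ge3$ and $\varepsilon>0$. In both cases, for every large $R$, there are a smooth positive definite $A$ and a smooth nonnegative solution $u$ such that:*

- *$1\le\operatorname{tr}A\le C(n,\varepsilon)$ and $\det A\ge R^{-1-\varepsilon}$;*
- *$A=I$ outside a set of measure at most $R^{-N+\varepsilon}$;*
- *the supremum in Theorem A is at least $\frac12$, and the infimum is at most $e^{-R}$.*

For $s\ge1$, the norms of $\Theta$ and $\mathcal K$ in $L^s$ are then at most $C(1+R^{1-N/s+2\varepsilon})$. So the Harnack inequality fails for every $s<N$. For $s>N$, the power $s/(s-N)$ in Theorem A cannot be lowered.

In these examples $1/\lambda_{\min}(A)\le C\mathcal K$, and the two points at which $u$ is compared tend to the centre of the ball. Hence **Bowman's conjecture is false for $n-1<p<n$ in every dimension $n\ge3$**. On the other hand, $\mathcal K\le n^n\lambda^{1-n}$ when $\lambda I\le A\le I$, so Theorem A gives the Harnack inequality for $p>n(n-1)$. For $n=3$ this replaces $p>9.58\ldots$ by $p>6$.

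The main tool is the following estimate, which is linear in $\Theta$ and holds down to $s=1$.

**Theorem C (logarithmic estimate).** *Let $1\le s<\infty$. If $u\ge0$ is a supersolution of (1) in $Q$ and $\inf_{Q^+}u\le1$, then*
$$\|\log^+u\|_{L^s(Q^*)}\le C(n,s)\,\|\Theta\|_{L^s(Q)} .$$

If $0\le u\le1$ is a solution, one of $u$ and $1-u$ is at least $\frac12$ on half of $Q^*$. So bounded solutions satisfy
$$\operatorname{osc}_{Q^+}u\le\big(1-e^{-C\|\Theta\|_{L^1(Q)}}\big)\operatorname{osc}_Qu .$$
For (2), this includes the endpoint $p=n-1$ of Bowman's oscillation estimate.

Finally, let $A=\omega(x)a(x,t)$, where $\nu I\le a\le\nu^{-1}I$, $0<\omega<\infty$ almost everywhere, and $\mu=\omega^{-n}\in L^1_{\rm loc}(\mathbb R^n)$. Write $\langle\cdot\rangle_B$ for the mean over $B$. The cylinders of [CFP] are
$$C_r(x,t)=B_r(x)\times(t-T(x,r),t),\qquad T(x,r)=r^2\langle\mu\rangle_{B_r(x)}^{1/n}.$$
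Let $C_r^\pm$ and $C_r^*$ be the images of $Q^\pm$ and $Q^*$ under the map
$$(x',t')\mapsto\big(x+\tfrac r2x',\ t+\tfrac14T(x,r)t'\big), \tag{3}$$
which takes $Q$ onto $C_r(x,t)$. Recall that $\mu\in A_\infty$ means that
$$[\mu]:=\sup_B\,\langle\mu\rangle_B\exp\langle\log(1/\mu)\rangle_B<\infty ,$$
the supremum being over balls.

**Theorem D (the exact class of weights).**

*(a) If $\mu\in A_\infty$, every nonnegative solution in $C_r(z)$ satisfies*
$$\sup_{C_r^-(z)}u\le C\inf_{C_r^+(z)}u. \tag{4}$$
*Every bounded solution satisfies $\operatorname{osc}_{C_\rho(z)}u\le C(\rho/r)^\alpha\operatorname{osc}_{C_r(z)}u$ for $\rho\le r$. The constants $C,\alpha>0$ depend only on $n$, $\nu$ and $[\mu]$.*

*(b) Conversely, if $n\ge2$ and (4) holds for $a=I$ with one constant in all cylinders, then $\mu\in A_\infty$.*

The condition $\omega\in A_{1+1/n}$ is equivalent to $\mu\in A_{n+1}$, and $A_{n+1}\subset A_\infty$. So (a) answers the question of [CFP]. For example, it covers $\omega=|x|^\beta$ for all $\beta<1$, whereas [CFP] requires $|\beta|$ to be small.

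We do not settle the endpoint $s=N$, the optimal $s$ for $n\le2$, or the exact critical exponent in terms of $1/\lambda$.

**Sources of the method.** We use Tso's area computation [Ts] and Mooney's envelope method [M], which Sen [S] adapted to uniformly parabolic equations. Kim and Lee [KL] combine Mooney's method with a weighted summation similar to the one in Section 3. We localize the contact points by measure instead of by barriers, which is what makes Theorem C linear in $\Theta$. Section 4 uses an idea of Domar [D]. The last step of Theorem D(a) follows the usual growth-lemma scheme [FS].

## 2. Contact sets

For a *vertex* $\zeta=(y,\tau)$, put
$$P_\zeta(x,t)=t-\tau-|x-y|^2 .$$
Let $G=\overline B\times[t_1,t_2]$ and $v\in C(G)$. A *contact point* of $\zeta$ is a point $z=(x,t)\in G$ such that $v(z)=P_\zeta(z)$ and $v\ge P_\zeta$ on $\overline B\times[t_1,t]$.

Let $\det_+H$ be the product of the positive parts of the eigenvalues of $H$, and define
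$$J[U]=(2-U_t)_+\,{\det}_+\big(2I+\tfrac12D^2U\big).$$
If $U$ is a supersolution, then
$$(2-U_t)+A:(4I+D^2U)\le2+4\operatorname{tr}A. \tag{5}$$
Where $J[U]>0$, apply the arithmetic–geometric mean inequality to $2-U_t$ and the $n$ eigenvalues of $A(4I+D^2U)$. This gives
$$J[U]\le2\Theta\quad\text{almost everywhere.} \tag{6}$$

**Lemma 1.** *Let $U$ be admissible near $G$. Let $\psi\in C(\mathbb R^n\times[t_1,t_2])$ be such that $\psi+|x|^2-t$ is convex in $x$ and nonincreasing in $t$. Put $v=U-\psi$. Let $S$ be a compact set of vertices such that, for each $\zeta\in S$, the function $v-P_\zeta$ is positive on the parabolic boundary of $G$ and negative somewhere in $G$. If $\Gamma$ is the set of all contact points of vertices in $S$, then*
$$|S|\le\int_\Gamma J[U].$$

*Proof.* Each $\zeta\in S$ has a contact point, at the first time when $\min_x(v-P_\zeta)$ vanishes. The set $\Gamma$ is compact and lies in the interior of $G$.

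Suppose first that $U$ and $\psi$ are smooth. At a contact point we have $v_t\le1$, $D^2v\ge-2I$, and
$$y=x+\tfrac12Dv,\qquad \tau=t-v-\tfrac14|Dv|^2 .$$
These formulas define a smooth map $(x,t)\mapsto(y,\tau)$ with $d\tau=(1-v_t)\,dt-Dv\cdot dy$. Its Jacobian is therefore $(1-v_t)\det(I+\frac12D^2v)$. On $\Gamma$ this lies between $0$ and $J[U]$, because $\psi_t\le1$ and $D^2\psi\ge-2I$. The area formula gives the claim.

In general, extend $\psi$ constantly in time and mollify $U$ and $\psi$. The hypotheses on $S$ persist, by compactness and uniform convergence. Limits of contact points are contact points, so the new contact sets eventually lie in any given neighbourhood of $\Gamma$.

In $J[U_\epsilon]$, the determinant factor converges in $L^{q/n}(G)$. The other factor converges in $L^p(G)$, or boundedly almost everywhere if $p=\infty$. Thus $J[U_\epsilon]\to J[U]$ in $L^1(G)$. Pass to the limit and then shrink the neighbourhood. ∎

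## 3. Proof of Theorem C

### 3.1 Envelopes

Let $G=\overline B_3\times[-4,0]$. Let $u\ge0$ be a supersolution near $G$ with $u(0,0)\le1$. Put $u_k=2^{-k}u$ for $k\ge0$.

The family $\mathcal P=\{P_{(y,\tau)}:y\in\mathbb R^n,\ \tau\ge-4\}$ is closed under midpoints. Indeed, the mean of $P_{(y,\tau)}$ and $P_{(y',\tau')}$ has vertex
$$\Big(\tfrac{y+y'}2,\ \tfrac{\tau+\tau'}2+\tfrac{|y-y'|^2}4\Big).$$
For $z=(x,t)\in\mathbb R^n\times[-4,0]$, define
$$\mathcal P_k(t)=\{P\in\mathcal P:P\le u_k\text{ on }\overline B_3\times[-4,t]\},\qquad \psi_k(z)=\sup_{P\in\mathcal P_k(t)}P(z).$$

Since $P_z\le0$ up to time $t$, we have $P_z\in\mathcal P_k(t)$. Hence $0\le\psi_k\le4$. Also $\psi_k\le u_k$ on $G$.

Each $P+|x|^2-t$ is an affine function of $x$ alone, and $\mathcal P_k(t)$ decreases with $t$. So $\psi_k+|x|^2-t$ is convex in $x$ and nonincreasing in $t$. It is also continuous. Indeed, by uniform continuity of $u$, for each $\epsilon>0$ there is $\delta>0$ such that $P\in\mathcal P_k(t)$ implies $P-\epsilon\in\mathcal P_k(t')$ for $t'\le t+\delta$.

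If $P\in\mathcal P_k(t)$, then $\frac12(P+P_z)\in\mathcal P_{k+1}(t)$. Thus $\psi_{k+1}\ge\frac12\psi_k$, and the sets
$$F_k=\{z\in G:\psi_k(z)<u_k(z)\}$$
decrease. Put $W=\sum_{k\ge0}\mathbf 1_{F_k}$. Then
$$F_k=\{W>k\},\qquad u\le4\cdot2^W. \tag{7}$$
For $\frac12\le\rho\le1$, let $D_\rho=B_\rho\times(-4,-4+2\rho)$.

**Lemma 2.** *Let $S\subset F_k\cap D_1$ be compact and let $v=u_k-\psi_k$. Then Lemma 1 applies, and $\Gamma\subset\{W=k+1\}$ up to a null set.*

*Proof.* Let $\zeta=(y,\tau)\in S$. On the parabolic boundary of $G$ we have $P_\zeta<0\le v$. Also $P_\zeta(0,0)>1\ge v(0,0)$. So Lemma 1 applies.

Let $z=(x,t)$ be a contact point of $\zeta$, and let $P\in\mathcal P_k(t)$. Up to time $t$ we have $P+P_\zeta\le\psi_k+v=u_k$. Hence $\frac12(P+P_\zeta)\in\mathcal P_{k+1}(t)$. Taking the supremum over $P$ gives
$$\psi_{k+1}(z)\ge\tfrac12\big(\psi_k(z)+v(z)\big)=u_{k+1}(z).$$
So $z\notin F_{k+1}$.

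Now suppose that $u$ is differentiable in $x$ at $z$ and that $z\notin F_k$. Then $v(z)=P_\zeta(z)=0$. Replace the convex function $\psi_k(\cdot,t)+|\cdot|^2$ by a supporting affine function at $x$. This produces a function $\varphi$, differentiable at $x$, with
$$\varphi\ge v(\cdot,t)\ge\max\{0,P_\zeta(\cdot,t)\},\qquad\varphi(x)=0 .$$
Therefore $DP_\zeta(z)=D\varphi(x)=0$, so $x=y$. Then $P_\zeta(z)=0$ gives $t=\tau$. Thus $z=\zeta\in F_k$, a contradiction. ∎

By Lemmas 1 and 2, inner regularity and (6),
$$|F_k\cap D_1|\le\int_{\{W=k+1\}}J[u_k]\le2\int_{\{W=k+1\}}\Theta. \tag{8}$$
Summing over $k$ gives
$$\int_{D_1}W\le2\int_G\Theta. \tag{9}$$

### 3.2 Higher moments

Let $s>1$ and $\frac12\le\rho<\rho'\le1$, and put $\delta=\rho'-\rho$. For $\zeta=(y,\tau)\in D_\rho$, the set
$$V_\zeta=\{P_\zeta>0,\ t<\tau+\delta^2\}$$
has measure $c_n\delta^{n+2}$, and its closure lies in $D_{\rho'}$. By (9), $|F_k\cap D_1|<|V_\zeta|$ whenever
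$$k\ge k_0:=\big\lceil C\delta^{-n-2}\|\Theta\|_{L^1(G)}\big\rceil .$$
For such $k$, there is a point of $V_\zeta$ at which $u_k-\psi_k=0<P_\zeta$. Every contact point of $\zeta$ precedes this point and satisfies $P_\zeta\ge0$, so it lies in $\overline{V_\zeta}$. Lemmas 1 and 2 now give
$$|F_k\cap D_\rho|\le2\int_{D_{\rho'}\cap\{W=k+1\}}\Theta\qquad(k\ge k_0).$$

For an integer $m$, let $W_m=\min(W,m)$ and $\Phi(\rho)=\int_{D_\rho}W_m^s$. Multiply the last inequality by $(k+1)^s-k^s$ and sum over $k_0\le k<m$. With Young's inequality, for any $\epsilon>0$,
$$\Phi(\rho)\le Ck_0^s+2s\int_{D_{\rho'}}\Theta W_m^{s-1}\le\epsilon\,\Phi(\rho')+C_\epsilon\,\delta^{-(n+2)s}\|\Theta\|_{L^s(G)}^s .$$
Take $\epsilon=2^{-(n+2)s-1}$ and iterate along $\rho_j=1-2^{-j}$, $j\ge1$. Since $\Phi$ is bounded, $\Phi(\frac12)\le C\|\Theta\|^s_{L^s(G)}$.

Let $m\to\infty$. Using (7), and (9) when $s=1$, we obtain
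$$\|\log^+u\|_{L^s(D_{1/2})}\le C\|\Theta\|_{L^s(G)}\qquad(1\le s<\infty). \tag{10}$$

### 3.3 A chain of cylinders

Let $z_0=(x_0,t_0)\in Q^+$ and $z_*=(x_*,t_*)\in Q^*$. Fix a large absolute integer $\ell$. Define $z_j=(x_j,t_j)$, $r$ and $O_j$ by
$$z_j=z_0+\tfrac j\ell(z_*-z_0),\qquad \tfrac72r^2=\tfrac{t_0-t_*}{\ell},\qquad O_j=B_{r/8}(x_j)\times\big(t_j-\tfrac{r^2}8,\,t_j+\tfrac{r^2}8\big).$$
Then $\frac1{7\ell}\le r^2\le\frac1\ell$, and $|x_{j+1}-x_j|\le3/\ell<r/4$.

Take $z=(x,t)$ equal to $z_0$ if $j=0$, or any point of $O_j$ if $1\le j<\ell$. The map
$$(x',t')\mapsto(x+rx',\ t+r^2t')$$
sends $G$ into $Q$, and sends $D_{1/2}$ onto a set containing $O_{j+1}$. It does not change the values of the coefficients.

To prove Theorem C, choose $z_0$ with $u(z_0)<2$. Apply (10) to the rescaling of $u/\max(1,u(z))$. This gives
$$\|\log^+u\|_{L^s(O_{j+1})}\le C\big(\log^+u(z)+\|\Theta\|_{L^s(Q)}\big).$$
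Choose the next point $z\in O_{j+1}$ where $\log^+u$ is at most its mean. After $\ell$ steps, $\|\log^+u\|_{L^s(O_\ell)}\le C\|\Theta\|_{L^s(Q)}$. As $z_*$ varies, a bounded number of the sets $O_\ell$ cover $Q^*$. ∎

## 4. Proof of Theorem A

**Lemma 3.** *Let $u$ be a subsolution near $G=\overline B_r(x_0)\times[t_0-r^2,t_0]$. If $u(x_0,t_0)\ge M>0$ and $u\le2M$ on $G$, then*
$$\int_{G\cap\{u>M/2\}}\Theta\ge c_0r^{n+2},\qquad c_0=c_0(n)>0 .$$

*Proof.* Normalize so that $r=M=1$ and $(x_0,t_0)=(0,0)$. Apply Lemma 1 with
$$U=\frac{2-u}{16}\ge0,\qquad\psi=0,\qquad S=\overline B_{0.1}\times[-0.09,-0.08].$$
For $\zeta\in S$, we have $P_\zeta<0$ on the parabolic boundary and $P_\zeta(0,0)\ge0.07>U(0,0)$. At a contact point $U\le0.09$, so $u>\frac12$. Conclude with (6). ∎

Consider the parabolic case. By homogeneity, it suffices to bound $u$ on $Q^-$ when $\inf_{Q^+}u\le1$. Put $K=\|\Theta\|_{L^s(Q)}$ and
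$$e_k=\int_{Q^*\cap\{2^{k-1}<u\le2^{k+1}\}}\Theta,\qquad r_k=(e_k/c_0)^{1/N}+2^{-k}.$$
Hölder's inequality and Theorem C give
$$\sum_{k\ge2}k^{s-1}e_k\le C\int_{Q^*}\Theta\,(\log^+u)^{s-1}\le CK^s .$$
Since $s>N$, for $k_0\ge2$ we have
$$\sum_{k\ge k_0}e_k^{1/N}\le(CK^s)^{1/N}\Big(\sum_{k\ge k_0}k^{-\frac{s-1}{N-1}}\Big)^{\frac{N-1}N}\le C\big(K^sk_0^{N-s}\big)^{1/N}.$$
So $\sum_{k\ge k_0}r_k<\frac14$ for some $k_0\le CK^{s/(s-N)}$.

Suppose that $u(z_{k_0})\ge2^{k_0}$ at some $z_{k_0}\in Q^-$. Given $z_k$ with $u(z_k)\ge2^k$, consider the closed cylinder of radius $r_k$ and height $r_k^2$ with top centre $z_k$. If $u\le2^{k+1}$ there, Lemma 3 would give $c_0r_k^N\le e_k$, which is false. So the cylinder contains a point $z_{k+1}$ with $u(z_{k+1})>2^{k+1}$.

All these cylinders lie in the compact set
$$Q'=\overline B_{5/4}\times[-\tfrac{13}4,-2]\subset Q^* .$$
This contradicts the continuity of $u$. Hence $\sup_{Q^-}u\le2^{k_0}$.

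In the elliptic case, divide $A$ by its trace. Then $u$ is a time-independent solution of (1), and $\Theta=2^{n+1}\mathcal K$. Theorem C bounds $\log^+u$ in $L^s(B_{3/2})$. The conclusion of Lemma 3 becomes $\int_{B_r(x_0)\cap\{u>M/2\}}\Theta\ge c_0r^n$. The same argument applies with spatial integrals and $N=n$. ∎

## 5. Proof of Theorem D

We use two standard facts [G, §7.3], [SW]:

- An $A_\infty$ weight is doubling, with a constant depending only on $n$ and $[\mu]$.
- If $\langle\mu\rangle_B\le C\langle\mu^\theta\rangle_B^{1/\theta}$ for some $\theta\in(0,1)$ and all balls $B$, then $\mu\in A_\infty$.

The map (3) transforms the equation into one of the same form in $Q$, with the same $\nu$ and $[\mu]$ and with $\langle\mu\rangle_{B_2}=1$. We call this *normalizing*. In part (a), constants may depend on $n$, $\nu$ and $[\mu]$.

**Lemma 4 (growth lemma).** *Let $\mu\in A_\infty$. For each $\delta>0$ there is $c(\delta)>0$ with the following property. If $u\ge0$ is a supersolution in $C_r$ and $|\{u\ge1\}\cap C_r^*|\ge\delta|C_r^*|$, then $u\ge c(\delta)$ on $C_r^+$.*

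Since $\Theta\le C(\omega+\omega^{-n})$, for $\omega\in A_{1+1/n}$ this follows at once from Theorem C with $s=1$. In general $\omega$ need not be integrable, and we need one more observation.

*Proof.* Return to the setting of §3.1. For $m\ge2$, let $Z=\{x\in B_3:\omega(x)>m\}$. Where $x\in Z$ and $J[u_k]>0$, inequality (5) gives $\operatorname{tr}(4I+D^2u_k)\le C$. So, for $x\in Z$,
$$J[u_k]\le C\big(\partial_t(t-u_{k+1})\big)_+ .$$
On $\{W=k+1\}$, the function $t-u_{k+1}$ equals $t-\psi_{k+1}$, which is nondecreasing in $t$ with values in $[-8,0]$. For almost every $x$, the time derivatives of these two functions agree almost everywhere on the set where the functions coincide. Therefore
$$\int_{\{W=k+1,\ x\in Z\}}J[u_k]\le C|Z| .$$
Outside $Z$ we have $\Theta\le C(m+\mu)$. Summing the first inequality of (8) over $k<i$ yields
$$|\{W\ge i\}\cap D_1|\le\frac Ci\Big(m+\int_{B_3}\mu\Big)+C|Z| . \tag{11}$$

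Now normalize $C_r$ to $Q$. Then $\langle\log^+(1/\mu)\rangle_{B_2}\le\log[\mu]+1$, so
$$|\{\omega>m\}\cap B_2|\le C/\log m .$$
Apply (11) and (7) in the cylinders of §3.3, whose radii are bounded below. Choose first $m$ and then $i$ large. For each $\epsilon\in(0,1)$ we obtain $M=M(\epsilon)\ge1$ such that, for each $z$ as in §3.3,
$$u(z)\le M^j\quad\Longrightarrow\quad|\{u>M^{j+1}\}\cap O_{j+1}|\le\epsilon|O_{j+1}| .$$
Following the chain, $u(z_0)\le1$ at some $z_0\in Q^+$ implies $|\{u>M^\ell\}\cap Q^*|\le C\epsilon$. Choose $\epsilon$ with $C\epsilon<\delta|Q^*|$, and apply this to $2M^\ell u$. The lemma follows with $c(\delta)=(2M^\ell)^{-1}$. ∎

**Proof of (a).** Since $T(x,r)=c_nr\,\mu(B_r(x))^{1/n}$, we have
$$T(y,\rho)\le\tfrac\rho r\,T(x,r)\ \text{ if }B_\rho(y)\subset B_r(x),\qquad T(x,2r)\le C\,T(x,r). \tag{12}$$
In particular, $C_{\rho/4}(z)\subset C_\rho^+(z)$. Apply Lemma 4 with $\delta=\frac12$ to a multiple of $u-\inf u$ or of $\sup u-u$. This gives
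$$\operatorname{osc}_{C_{\rho/4}(z)}u\le(1-c)\operatorname{osc}_{C_\rho(z)}u, \tag{13}$$
and the Hölder estimate follows by iteration.

To prove (4), normalize the cylinder to $Q$. Then $T(x,\rho)\le2\rho$ whenever $B_\rho(x)\subset B_2$.

Put $t'=t+\frac12T(x,8\rho)$. By (12), $C_\rho(x,t)$ lies in $C^*_{8\rho}(x,t')$ and fills a fixed fraction of it. Also $C_{2\rho}(x,t')\subset C^+_{8\rho}(x,t')$. If $C_{8\rho}(x,t')\subset Q$, Lemma 4 therefore gives
$$\inf_{C_{2\rho}(x,t')}u\ge c\inf_{C_\rho(x,t)}u .$$

Start from $z\in Q'$ and $\rho\le\rho_0:=1/200$, and repeat this step until the radius exceeds $\rho_0$. Time advances by at most $16\rho_0$, so all the cylinders stay in $Q^*$. By doubling, the last one has measure bounded below. One more application of Lemma 4, in $Q$, gives a fixed $\gamma>0$ such that
$$\inf_{Q^+}u\ge c\rho^\gamma\inf_{C_\rho(z)}u\qquad(z\in Q',\ \rho\le\rho_0). \tag{14}$$

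Assume $\inf_{Q^+}u\le1$. Suppose that $z\in Q'$, $\rho\le\rho_0$, $u(z)\ge M$, and $u\le2M$ on $C_\rho(z)$. By (13), $u\ge M/2$ on $C_{\theta\rho}(z)$ for a fixed $\theta>0$. Then (14) gives $M\le C'\rho^{-\gamma}$.

Put $\rho_k=(2C'2^{-k})^{1/\gamma}$, and fix $k_0$ with $\sum_{k\ge k_0}\rho_k\le\rho_0$. If $k\ge k_0$, $z_k\in Q'$ and $u(z_k)\ge2^k$, there must be $z_{k+1}\in C_{\rho_k}(z_k)$ with $u(z_{k+1})>2^{k+1}$. A sequence of such points starting in $Q^-$ would stay in $Q'$, contradicting continuity. Hence $\sup_{Q^-}u\le2^{k_0}$. ∎

**Proof of (b).** Fix a ball and normalize. Put $b=1/\omega$, so that $\langle b^n\rangle_{B_2}=1$. The Dirichlet Green operator $\mathcal G$ of $-\Delta$ on $B_2$ maps $L^{3n/4}$ to $C(\overline B_2)$, with some norm $C_0$.

Let $\kappa=(2C_0\|b\|_{L^{3n/4}(B_2)})^{-1}$. The Neumann series gives a continuous $\phi$ with
$$\phi=1+\kappa\,\mathcal G(b\phi),\qquad1\le\phi\le2 .$$
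Since $-\Delta\phi=\kappa b\phi\in L^n$, we have $\phi\in W^{2,n}_{\rm loc}$. Thus $u=e^{-\kappa t}\phi(x)$ is an admissible solution of $u_t=\omega\Delta u$.

By (4), $e^{2\kappa}=u(0,-\frac52)/u(0,-\frac12)\le C$. Hence $\|b\|_{L^{3n/4}(B_2)}\ge c$. Undoing the normalization gives $\langle\mu\rangle_B\le C\langle\mu^{3/4}\rangle_B^{4/3}$ for every ball $B$. So $\mu\in A_\infty$. ∎

## 6. Proof of Theorem B

The idea is as follows. Tangential diffusion along a saddle surface can push a particle towards either side of the surface. It can therefore hold the particle in a very thin layer over a long distance. If the layer is finely perforated, it has a convex direction at every boundary point, and this lets us keep particles that start outside away from it.

### Setup

Fix $\delta\in(0,\frac1{10})$ with $7n\delta<\varepsilon$, and an integer $m\ge3/\delta$. Constants may depend on $n$, $\delta$ and $m$, but not on $R$. Put
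$$h=R^{-1+\delta},\qquad l=R^{-1+2\delta},\qquad\beta=R^{1+\delta}.$$
We work in $\Omega=B_{2R}$ in the elliptic case, and in $\Omega=B_{2R}\times(-\frac32R^2,\frac52R^2)$ in the parabolic case. Write $\mathcal M=A:D^2-\partial_t$.

Write $x=(x',x_3,x'')$ with $x'=(x_1,x_2)$, and set
$$f(x')=e^{x_2}\cos x_1,\qquad\xi=x_3-f(x').$$
The eigenvalues of $D^2f$ are $\pm e^{x_2}$. With a large constant $\alpha$ chosen below, put
$$\begin{aligned}
&w=(x_2,x''),&&\vartheta=\alpha^{3/4}x_1&&\text{(elliptic case)},\\
&w=(x_1+t,x_2,x''),&&\vartheta=-\alpha^{3/2}t&&\text{(parabolic case)}.
\end{aligned}$$

Let $\Lambda=l\big(\mathbb Z^2+(\frac12,\frac12)\big)$ and $d=\operatorname{dist}(x',\Lambda)$. For $j\in\{4,m\}$, put
$$H_j(x')=\sum_{y\in\Lambda}\Big(\frac h{|x'-y|}\Big)^j\in(0,\infty].$$

Choose a smooth function $\chi_0$ on $[0,\infty)$ that equals $2r^2$ for $r\le\frac1{100}$, is constant for $r\ge\frac13$, and satisfies $\chi_0'\ge0$ and $\chi_0''\ge-\frac16$. Then $\chi(x')=l^2\chi_0(d/l)$ is smooth, and
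$$0\le\chi\le Cl^2,\qquad|D\chi|\le Cl,\qquad-\tfrac16I\le D^2\chi\le CI .$$
Moreover, $D^2\chi=4I$ where $d\le l/100$.

### Step 1. A subsolution in a perforated layer

Define
$$g=e^{-\alpha|w|^2}-e^{-\alpha},\qquad\pi=\Big(\frac{(|\xi|-\chi)_+}h\Big)^m,\qquad\phi=e^\vartheta(g-\pi-H_m).$$
The function $\pi=h^{-m}\big[(\xi-\chi)_+^m+(-\xi-\chi)_+^m\big]$ is $C^2$. On the compact set $E=\overline\Omega\cap\{\phi\ge0\}$ we have
$$|w|\le1,\qquad\pi\le1,\qquad|\xi|\le2h,\qquad d\ge h. \tag{15}$$
We choose, at each point of $E$, a matrix $A$ for which $\mathcal M\phi>0$.

Let $\pm$ be the sign of $\xi$ at the point (either sign if $\xi=0$), and put $\eta=\pm\xi-\chi$. Choose a unit vector $e\in\mathbb R^2$ as follows:

- if $d\le l/100$, take $e$ tangent to the circle about the nearest lattice point;
- otherwise, take $e$ to be an eigenvector for the positive eigenvalue of $\pm D^2f$.

In both cases $(\pm D^2f+D^2\chi)e\cdot e\ge\frac16$, because $\frac13\le e^{x_2}\le3$. Put $\sigma=e\otimes e+c_1e^\perp\otimes e^\perp$, where the constant $0<c_1\le\frac1{2m+2}$ is so small that
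$$\sigma:(\pm D^2f+D^2\chi)\ge\tfrac1{10}.$$
Define $A$ by its quadratic form on $p=(p',p_3,p'')$:
$$Ap\cdot p=\sigma(p'+p_3Df)\cdot(p'+p_3Df)+R^{-1}p_3^2+|p''|^2 .$$
Then $1\le\operatorname{tr}A\le C$, $\det A=c_1/R$, and $AD\xi=R^{-1}e_3$. On functions independent of $x_3$, the matrix $A$ acts as $\sigma\oplus I$. Consequently, for large $R$,
$$\mathcal M\eta\le-\tfrac1{10},\qquad AD\eta\cdot D\eta\le R^{-1}+Cl^2\le2R^{-1},\qquad|AD\eta|\le Cl. \tag{16}$$

*The term $g$.* For $|w|\le1$, direct differentiation gives
$$e^{-\vartheta}\mathcal M(e^\vartheta g)\ge\big(c_1\alpha^2|w|^2+c_1\alpha^{3/2}-C_n\alpha\big)e^{-\alpha|w|^2}-\alpha^{3/2}e^{-\alpha}.$$
Considering $|w|\le\frac12$ and $|w|\ge\frac12$ separately, we can fix $\alpha$, independent of $R$, so that the right side is at least $e^{-\alpha}$.

For the other two terms we use that, for $F\ge0$,
$$e^{-\vartheta}\mathcal M(e^\vartheta F)\le\mathcal MF+C|ADF|+CF. \tag{17}$$

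*The term $\pi$.* Put $Y=\eta_+/h\in[0,1]$. By (16), for large $R$, the right side of (17) with $F=\pi$ is at most
$$\frac mh\,Y^{m-2}\Big(-\frac Y{20}+2mR^{-\delta}\Big)\le Ch^{-1}R^{-\delta(m-1)}=o(1).$$

*The term $H_m$.* Consider the summands with $|x'-y|>l/100$. Their sum and its first two derivatives are $O((h/l)^ml^{-2})=o(1)$. If $d\le l/100$, there is one further summand, $F=(h/d)^m$. It satisfies
$$\mathcal MF=\big(-m+c_1m(m+1)\big)\frac F{d^2}\le-\frac{mF}{2d^2}.$$
For large $R$ this absorbs $C|ADF|+CF\le CF/d$.

Altogether, $e^{-\vartheta}\mathcal M\phi\ge e^{-\alpha}-o(1)>0$, uniformly on $E$.

At the point $z_*$ given by $x=e_3$ and $t=0$, we have $\phi(z_*)=1-e^{-\alpha}-o(1)\ge\frac12$. Also $\phi\le e^{C_2R}$ on $\overline\Omega$ for a constant $C_2$. In the parabolic case this uses $|t|\le2R+1$ on $E$.

### Step 2. A supersolution around the layer

Put
$$\Psi=\frac{\xi^2}{h^2}+H_4+|w|^2,\qquad\Sigma=\overline\Omega\cap\{8\le\Psi\le10\},\qquad\mathcal O=\{\Psi<11\}.$$
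By (15), $\Psi\le4+(1+o(1))+1<7$ on $E$. On $\mathcal O$ we have $|w|\le4$, $|\xi|\le4h$ and $d\ge h/2$. Hence
$$|\mathcal O\cap\Omega|\le ChR=CR^\delta . \tag{18}$$
Also, on $\mathcal O$,
$$|\Psi_t|\le C,\qquad|D\Psi|^2+|D^2\Psi|\le Ch^{-2},$$
$$D^2\Psi=2h^{-2}D\xi\otimes D\xi+D^2H_4+O(h^{-1}).$$

Fix a point of $\Sigma$. Since
$$\Delta H_4=16\sum_{y\in\Lambda}\frac{h^4}{|x'-y|^{6}}\ge\frac{16h^4}{l^{6}}=16h^{-2}R^{-6\delta},$$
there is $i\in\{1,2\}$ with $\partial_{ii}H_4\ge h^{-2}R^{-6\delta}$. For $X=a(e_i+\partial_if\,e_3)+be_3$ we have $D\xi\cdot X=b$. So
$$D^2\Psi X\cdot X\ge2h^{-2}b^2+h^{-2}R^{-6\delta}a^2-Ch^{-1}|X|^2\ge ch^{-2}R^{-6\delta}|X|^2,$$
where we used $7\delta<1$.

These vectors $X$ form a plane, so we may choose a unit vector $X$ in it orthogonal to $D\Psi$. Choose a unit vector $\mathbf n\perp X$ with $D\Psi\in\mathbb R\mathbf n$, and put
$$A=X\otimes X+R^{-7\delta}\big(I-\mathbf n\otimes\mathbf n+\beta^{-1}\mathbf n\otimes\mathbf n\big).$$
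Then $1\le\operatorname{tr}A\le C$ and $\det A\ge R^{-1-7n\delta}$. For large $R$,
$$\mathcal M\Psi-\beta AD\Psi\cdot D\Psi\ge ch^{-2}R^{-6\delta}-Ch^{-2}R^{-7\delta}-C>0 .$$
Equivalently, $\mathcal Me^{-\beta\Psi}<0$ at this point.

### Step 3. Gluing

The set of matrices
$$\mathcal A=\{A>0:\ 1\le\operatorname{tr}A\le C,\ \det A\ge R^{-1-7n\delta}\}$$
is convex. It contains $I$ and all the matrices chosen above. The inequalities in Steps 1 and 2 are strict and affine in $A$. The sets $E$ and $\Sigma$ are disjoint compact subsets of the open set $\mathcal O$.

A partition of unity therefore gives a smooth $\mathcal A$-valued field $A$, equal to $I$ outside $\mathcal O$, such that
$$\mathcal M\phi>0\ \text{ on }E,\qquad\mathcal Me^{-\beta\Psi}<0\ \text{ on }\Sigma .$$
In the elliptic case $A$ is independent of $t$.

For fixed $R$, this field is smooth and uniformly elliptic. Let $u$ solve $\mathcal Mu=0$ in $\Omega$, with the continuous data $\phi_+$ on the (parabolic) boundary. Then $0\le u\le e^{C_2R}$. A positive maximum of $\phi_+-u$ would contradict $\mathcal M\phi>0$ on $E$. So $u\ge\phi_+$, and $u(z_*)\ge\frac12$.

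Let $0\le\varrho\le1$ be smooth, equal to $1$ on $(-\infty,9]$ and to $0$ on $[10,\infty]$. Put
$$V=\varrho(\Psi)e^{-\beta(\Psi-8)}+e^{-\beta/2}(4R^2-|x|^2).$$
On $\{\Psi>8\}$, applying $\mathcal M$ to the first term gives at most $C\beta^2h^{-2}e^{-\beta}$. Applying it to the second gives at most $-2e^{-\beta/2}$. So $\mathcal MV<0$ there.

Moreover, $V\ge1$ on $\{\Psi\le8\}$, and $u=0\le V$ at (parabolic) boundary points where $\Psi>8$. The maximum principle gives $u\le e^{C_2R}V$.

At $x=0$ we have $\xi=-1$, so $\Psi>10$ at all times. Hence, at $x=0$,
$$u\le4R^2e^{C_2R-\beta/2}\le e^{-R}.$$

Finally, rescale by $(x,t)\mapsto(x/R,\ t/R^2-\frac52)$. This maps $\Omega$ onto $Q$ and $z_*$ into $Q^-$. In the elliptic case it maps $\Omega$ onto $B_2$ and $z_*$ into $B_1$. By (18), $A=I$ outside a set of measure at most $CR^{\delta-N}\le R^{-N+\varepsilon}$. ∎

## References

[AS] S. N. Armstrong, C. K. Smart, *Regularity and stochastic homogenization of fully nonlinear equations without uniform ellipticity*, Ann. Probab. 42 (2014).

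[B] D. Bowman, *Harnack inequality for non-uniformly elliptic equations in non-divergence form*, arXiv:2604.13303.

[BS] P. Bella, M. Schäffner, *Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations*, Comm. Pure Appl. Math. 74 (2021).

[CFP] S. Cho, J. Fang, T. Phan, *Harnack inequality for singular or degenerate parabolic equations in non-divergence form*, arXiv:2409.09437.

[CS] F. Chiarenza, R. Serapioni, *A Harnack inequality for degenerate parabolic equations*, Comm. Partial Differential Equations 9 (1984).

[D] Y. Domar, *On the existence of a largest subharmonic minorant of a given function*, Ark. Mat. 3 (1957).

[FKS] E. Fabes, C. Kenig, R. Serapioni, *The local regularity of solutions of degenerate elliptic equations*, Comm. Partial Differential Equations 7 (1982).

[FS] E. Ferretti, M. V. Safonov, *Growth theorems and Harnack inequality for second order parabolic equations*, Contemp. Math. 277 (2001).

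[G] L. Grafakos, *Classical Fourier Analysis*, 3rd ed., Springer, 2014.

[KL] J. Kim, S.-C. Lee, *Logarithmic Hessian estimates for non-uniformly elliptic equations in non-divergence form*, arXiv:2610.09494.

[KS] N. V. Krylov, M. V. Safonov, *A certain property of solutions of parabolic equations with measurable coefficients*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

[M] C. Mooney, *A proof of the Krylov–Safonov theorem without localization*, Comm. Partial Differential Equations 44 (2019).

[S] A. Sen, *A global proof of the weak Harnack inequality for parabolic equations in non-divergence form*, arXiv:2606.05063.

[SW] J.-O. Strömberg, R. L. Wheeden, *Fractional integrals on weighted $H^p$ and $L^p$ spaces*, Trans. Amer. Math. Soc. 287 (1985).

[Tr] N. S. Trudinger, *On the regularity of generalized solutions of linear, non-uniformly elliptic equations*, Arch. Rational Mech. Anal. 42 (1971).

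[Ts] K. Tso, *On an Aleksandrov–Bakel'man type maximum principle for second-order parabolic equations*, Comm. Partial Differential Equations 10 (1985).
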